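\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}[1]{\mathcal{F}(#1)}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\eps}{\varepsilon}
\newcommand{\conv}{\operatorname{conv}}

\begin{document}

\title{FREE SPACES OVER SOME CLASSICAL BANACH SPACES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be $\ell_p$ or $L_p$, with $1<p<\infty$. We prove that a Banach space which does not contain $\ell_1$ is isomorphic to a complemented subspace of the Lipschitz-free space over $X$ if and only if it is isomorphic to a quotient of $X$ and has the approximation property. We also show that the Lipschitz-free space over $\ell_1$ has the Dunford--Pettis property. It follows that the free spaces over $c_0$, over $\ell_p$ $(1\leq p<\infty)$ and over $L_p$ $(1<p<\infty,\ p\neq2)$ are pairwise non-isomorphic.
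\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a metric space with a distinguished point $0$. The Lipschitz functions $f:M\to\R$ with $f(0)=0$, normed by their Lipschitz constant $\norm{f}_L$, form a Banach space $Lip_0(M)$. The evaluations $\delta(x)$, $x\in M$, span a closed subspace $\F{M}$ of $Lip_0(M)^*$, called the Lipschitz-free space over $M$. Its dual is $Lip_0(M)$, and on bounded sets the weak$^*$ topology is the topology of pointwise convergence. Every Lipschitz map $\varphi$ from $M$ to a Banach space, with $\varphi(0)=0$, can be written $T\circ\delta$ for a unique operator $T$ on $\F{M}$, and $\norm{T}=\norm{\varphi}_L$. We refer to \cite{GK,W} for these facts. All Banach spaces are real, and $L_p$ stands for $L_p[0,1]$.

The linear structure of $\F{M}$ is best understood when $M$ is far from containing curves. Dalet \cite{D} proved that the free space over a countable proper metric space is a dual space with the metric approximation property, and that over an infinite proper ultrametric space it is isomorphic to $\ell_1$. Aliaga, Gartland, Petitjean and Proch\'azka \cite{AGPP} showed that, for complete $M$, the space $\F{M}$ has the Schur property exactly when $M$ is purely $1$-unrectifiable. We will be concerned with the opposite situation, where $M$ is a Banach space $X$, and with the following question: what does the isomorphism class of $\F{X}$ remember about $X$?

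\medskip

\noindent Recall that $X$ has the approximation property (AP) if its identity is a limit, uniformly on compact sets, of finite rank operators. If their norms can be bounded by $\lambda$, then $X$ has the $\lambda$-bounded approximation property ($\lambda$-BAP, or BAP when $\lambda$ is not specified). By a theorem of Grothendieck, a reflexive space with the AP has the $1$-BAP (see \cite{LT}). An operator is completely continuous if it maps weakly null sequences to norm null sequences. A space has the Dunford--Pettis property if every weakly compact operator defined on it is completely continuous.

\medskip

\noindent Godefroy and Kalton \cite{GK} proved that a separable Banach space $X$ is isometric to a complemented subspace of $\F{X}$, and that $X$ has the $\lambda$-BAP if and only if $\F{X}$ does. Much information can be lost, however: Dutrieux and Ferenczi \cite{DF} showed that $\F{C(K)}$ is isomorphic to $\F{c_0}$ for every infinite compact metric space $K$. The work of Kochanek and Perneck\'a \cite{KP}, combined with \cite{ANPP}, shows that $\F{X}$ is weakly sequentially complete when $X$ is superreflexive. This separates $\F{\ell_p}$ from $\F{c_0}$ for $1<p<\infty$. Recently, C\'uth and Kalenda \cite{CK} proved that for separable $X$ the space $\F{X}$ is complemented in its bidual if and only if $X$ is isomorphic to a Hilbert space, which singles out $\F{\ell_2}$. Mason \cite{Ma} obtained the Dunford--Pettis property for $\F{\R^n}$. To our knowledge, it remained open whether the spaces $\F{\ell_p}$ and $\F{L_p}$, for $1<p<\infty$ and $p\neq 2$, are all isomorphic to one another.

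In this article we describe all the complemented subspaces of these free spaces which do not contain $\ell_1$. For $X=\ell_p$ or $L_p$ with $1<p<\infty$, they are exactly the quotients of $X$ with the AP (Theorem \ref{main}). We also prove that $\F{\ell_1}$ has the Dunford--Pettis property (Theorem \ref{DP}). We deduce that the free spaces over $c_0$, the spaces $\ell_p$ and the reflexive spaces $L_p$ are pairwise non-isomorphic, apart from the identity $\ell_2=L_2$ (Theorem \ref{classif}). Both halves of the description hold more generally. In Section 2 we obtain a necessary condition for every separable $X$ with the BAP. It shows that, among such spaces not containing $\ell_1$, the free space $\F{X}$ remembers reflexivity, superreflexivity, and the type and cotype of $X^*$. In Section 3 we obtain a sufficient condition for every reflexive $X$ with an unconditional basis.

\section{Spaces with the bounded approximation property}

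The main result of this section is the following.

\begin{thm}\label{necessary}
Let $X$ be a separable Banach space with the BAP. Let $Y$ be a Banach space which does not contain $\ell_1$ and is isomorphic to a complemented subspace of $\F{X}$. There is a finite Borel measure $\mu$ on $X$ such that:
\begin{enumerate}
\item for every $1\leq r<\infty$, the dual $Y^*$ is isomorphic to a subspace of an ultrapower of $L_r(\mu;X^*)$;
\item if $X$ is reflexive, then for every $1<r<\infty$, the space $Y$ is isomorphic to a quotient of $L_r(\mu;X)$.
\end{enumerate}
\end{thm}

\noindent Two definitions are needed for the proof.

\begin{defn}
\
\begin{enumerate}
\item A subset $W$ of a Banach space is weakly precompact if every sequence in $W$ has a weakly Cauchy subsequence. By Rosenthal's theorem, the unit ball of a space not containing $\ell_1$ is weakly precompact.
\item For a Lipschitz function $f$ on $X$ and $x\in X$, we set
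$$|\nabla f|(x)=\inf_{r>0}\norm{f_{|B(x,r)}}_L.$$
\end{enumerate}
\end{defn}

The function $|\nabla f|$ is upper semicontinuous, is subadditive in $f$, and equals $\norm{Df}$ when $f$ is of class $C^1$. If $m_{x,y}$ is the uniform probability on the segment $[x,y]$, then
\begin{equation}\label{segment}
|f(x)-f(y)|\leq\norm{x-y}\int|\nabla f|\,dm_{x,y}.
\end{equation}
In particular $\norm{f}_L=\sup|\nabla f|$. For bounded Lipschitz functions $w$ and $f$,
\begin{equation}\label{product}
|\nabla(wf)|\leq|w|\,|\nabla f|+\norm{w}_L\norm{f}_\infty.
\end{equation}

We will use the compact reduction theorem of Aliaga, No\^us, Petitjean and Proch\'azka \cite{ANPP}: if $M$ is complete and $W\subset\F{M}$ is weakly precompact, then for every $\eps>0$ there is a compact set $K\subset M$ such that $W\subset\F{K}+\eps B_{\F{M}}$.

The next proposition says that weakly precompact sets are uniformly integrable. The way functions are glued in its proof comes from Bourgain's work on spaces of smooth functions \cite{B1,B2}, which was applied to free spaces in \cite{CDW,KP}.

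\begin{prop}\label{UI}
Let $X$ be a separable Banach space, $W\subset\F{X}$ a weakly precompact set and $\eps>0$.
\begin{enumerate}
\item[(a)] There is a finite Borel measure $\mu$ on $X$ such that, for all $u\in W$ and $f\in Lip_0(X)$,
$$|\langle f,u\rangle|\leq\int|\nabla f|\,d\mu+\eps\norm{f}_L.$$
\item[(b)] If $X=\ell_1$, there are a finite Borel measure $\mu$ and $N\in\N$ such that, for all $u\in W$ and every $f\in Lip_0(\ell_1)$ which is a $C^1$ function of finitely many coordinates,
$$|\langle f,u\rangle|\leq\int\max_{i\leq N}|\partial_if|\,d\mu+\eps\norm{f}_L.$$
\end{enumerate}
\end{prop}

\begin{proof}
We treat both cases together, with $6\eps$ in place of $\eps$. Call $f$ admissible if it is allowed in the statement. Put $G_nf=|\nabla f|$ in case (a) and $G_nf=\max_{i\leq n}|\partial_if|$ in case (b).

By compact reduction, there is a compact convex set $K\ni0$ such that each $u\in W$ is within distance $\eps$ of some $u'\in\operatorname{span}\delta(K)$. Set $C=\sup_{u\in W}\norm{u}+\eps$. We can write $u'$ as a finite sum $\sum a_i(\delta(x_i)-\delta(y_i))$ with $x_i,y_i\in K$ and $\sum|a_i|\norm{x_i-y_i}=\norm{u'}$. The measure $\nu_u=\sum|a_i|\norm{x_i-y_i}m_{x_i,y_i}$ is carried by $K$ and has mass at most $C$. By \eqref{segment},
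\begin{equation}\label{mass}
|\langle f,u'\rangle|\leq\int|\nabla f|\,d\nu_u\qquad(f\in Lip_0(X)).
\end{equation}
Let $\mathcal M$ be the weak$^*$ closure of $\{\nu_u:u\in W\}$ in $C(K)^*$. It is compact and metrizable. Fix a dense sequence $(z_j)$ in $X$, made of finitely supported vectors in case (b), and put $\sigma=\sum_j2^{-j}m_{0,z_j}$.

\medskip

\noindent\emph{Claim. For every $\nu\in\mathcal M$ there are $n\in\N$ and a neighborhood $\mathcal V$ of $\nu$ such that
$$|\langle f,u'\rangle|\leq n\int G_nf\,d(\nu+\sigma)+5\eps\norm{f}_L$$
whenever $f$ is admissible, $u\in W$ and $\nu_u\in\mathcal V$.}

\medskip

\noindent The claim implies the proposition. Indeed, cover $\mathcal M$ by finitely many of these neighborhoods, attached to measures $\nu^1,\dots,\nu^s$. Let $N$ be the largest of the corresponding integers, and take $\mu=N(\sigma+\nu^1+\dots+\nu^s)$.

Suppose that the claim fails at $\nu$. There are $u_n\in W$ and admissible $f_n$ with $\norm{f_n}_L=1$, such that the measures $\nu_n=\nu_{u_n}$ tend to $\nu$ and
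$$C\geq\langle f_n,u_n'\rangle>n\int G_nf_n\,d(\nu+\sigma)+5\eps.$$
Thus $\int G_nf_n\,d(\nu+\sigma)\to0$. For fixed $j$ and large $n$ we have
$$|f_n(z_j)|\leq2^j\norm{z_j}\int G_nf_n\,d\sigma.$$
Hence $f_n\to0$ pointwise, and uniformly on $K$. Compose $f_n$ with a $1$-Lipschitz $C^1$ function on $\R$ which is the identity on $[-\alpha_n,\alpha_n]$ and is bounded by $2\alpha_n$, where $\alpha_n=\sup_K|f_n|+1/n$. This does not change $f_n$ on $K$ and does not increase $G_nf_n$. So we may assume that
$$\norm{f_n}_L\leq1,\quad\norm{f_n}_\infty\to0,\quad\langle f_n,u_n'\rangle>5\eps,\quad\int G_nf_n\,d\nu\to0.$$

As $L\to\infty$, the $L$-Lipschitz functions $x\mapsto\sup_z\big(G_nf_n(z)-L\norm{x-z}\big)$ decrease to the upper semicontinuous function $G_nf_n$. We thus obtain Lipschitz functions $h_n$ on $X$ with $G_nf_n\leq h_n\leq1$ and $\int h_n\,d\nu\to0$. In case (b), each $h_n$ depends on finitely many coordinates.

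We now choose $n_1<n_2<\cdots$ inductively. Once $n_1,\dots,n_{k-1}$ are known, set $w_k=\prod_{j<k}(1-h_{n_j})$, and take $n_k$ so large that:
\begin{itemize}
\item $\int h_{n_k}\,d\nu\leq2^{-k}\eps$;
\item $\norm{w_k}_L\norm{f_{n_k}}_\infty\leq2^{-k}\min(1,\eps/C)$;
\item $\int(1-w_k)\,d\nu_{n_k}\leq\eps$;
\item in case (b), $f_{n_{k-1}}$ depends only on the first $n_k$ coordinates.
\end{itemize}
The third condition can be met because $\int(1-w_k)\,d\nu\leq\sum_{j<k}\int h_{n_j}\,d\nu<\eps$.

Put $g_k=w_kf_{n_k}$. By \eqref{product}, $\norm{g_k}_L\leq2$ and $|\nabla(f_{n_k}-g_k)|\leq1-w_k+\eps/C$. Then \eqref{mass} gives $\langle g_k,u_{n_k}'\rangle>3\eps$, and therefore
\begin{equation}\label{large}
\langle g_k,u_{n_k}\rangle>\eps\qquad(k\in\N).
\end{equation}

Next, let $g=\sum_{k\leq m}\pm g_k$. Note that $w_kh_{n_k}=w_k-w_{k+1}$, so $\sum_kw_kh_{n_k}\leq1$. In case (a), \eqref{product} gives
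$$|\nabla g|\leq\sum_k(w_kh_{n_k}+2^{-k})\leq2.$$
In case (b), $g$ is a Lipschitz function of finitely many coordinates, and for each $i$ we have, almost everywhere in these coordinates,
$$|\partial_ig|\leq\sum_k\big(w_k|\partial_if_{n_k}|+2^{-k}\big).$$
Here $|\partial_if_{n_k}|\leq h_{n_k}$ if $i\leq n_k$, and $\partial_if_{n_k}=0$ if $i>n_{k+1}$. At most one index $k$ is in neither situation, so $|\partial_ig|\leq3$. In both cases $\norm{g}_L\leq3$.

Hence $u\mapsto(\langle g_k,u\rangle)_k$ is a bounded operator from $\F{X}$ to $\ell_1$. By the Schur property, it maps $W$ to a relatively compact set. Thus $\sup_{u\in W}|\langle g_k,u\rangle|\to0$, which contradicts \eqref{large}.
\end{proof}

To apply this to a whole space of functions at once, we regularize in a linear way, as in \cite{GK}. Let $X$ be separable with the $\lambda$-BAP, and let $(P_n)$ be finite rank operators of norm at most $\lambda$ which tend strongly to the identity. For $f\in Lip_0(X)$, convolve the restriction of $f$ to $P_nX$ with a smooth probability density supported in the ball of radius $1/n$, compose with $P_n$, and subtract the value at $0$. This defines operators $\Theta_n$ on $Lip_0(X)$ such that
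\begin{equation}\label{smooth}
\norm{\Theta_n}\leq\lambda,\qquad\Theta_nf\text{ is of class }C^1,\qquad\Theta_nf\to f\text{ weak}^*.
\end{equation}
For $X=\ell_1$ we use the coordinate projections, so that $\Theta_nf$ depends on finitely many coordinates. Below, $\norm{\cdot}_1$ is the norm of $L_1(\mu;E)$.

\begin{lem}\label{gradient}
Let $X$ be separable with the BAP, $T:\F{X}\to Y$ an operator, $W\subset\F{X}$ weakly precompact and $\eps>0$. Put $E=X^*$. There are a finite Borel measure $\mu$ on $X$ and a bounded sequence of operators $U_n:Y^*\to L_\infty(\mu;E)$ such that
$$|\langle y^*,Tu\rangle|\leq\liminf_n\norm{U_ny^*}_1+\eps\norm{y^*}\qquad(u\in W,\ y^*\in Y^*).$$
If $X=\ell_1$, one may take instead $E=\ell_\infty^N$ for some $N$. Whenever $E$ is reflexive, the sequence $(U_n)$ may be taken constant.
\end{lem}

\begin{proof}
Apply Proposition \ref{UI} with a number $\eps'>0$ such that $\lambda\norm{T}\eps'\leq\eps$. For a $C^1$ function $f$, write $df=Df$ in case (a) and $df=(\partial_if)_{i\leq N}$ in case (b). Define $U_ny^*=d(\Theta_nT^*y^*)$, so that $\norm{U_n}\leq\lambda\norm{T}$.

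Fix $y^*$. Any functions $f_m\in\conv\{\Theta_nT^*y^*:n\geq m\}$ tend weak$^*$ to $T^*y^*$ and satisfy $\norm{f_m}_L\leq\lambda\norm{T}\norm{y^*}$. Therefore
\begin{equation}\label{convex}
|\langle y^*,Tu\rangle|\leq\liminf_m\norm{df_m}_1+\eps\norm{y^*}\qquad(u\in W).
\end{equation}
The choice $f_m=\Theta_mT^*y^*$ gives the first two assertions.

If $E$ is reflexive, so is $L_2(\mu;E)$. Let $Uy^*$ be the weak limit of $(U_ny^*)$ in this space along a fixed free ultrafilter. The map $U$ is linear. Balls of $L_\infty(\mu;E)$ are weakly closed in $L_2(\mu;E)$, so $U$ is bounded from $Y^*$ to $L_\infty(\mu;E)$. By Mazur's theorem, for each $y^*$ we can choose the $f_m$ so that $df_m\to Uy^*$ in the norm of $L_2(\mu;E)$. Then \eqref{convex} is the desired inequality for $U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{necessary}]
Take operators $S:Y\to\F{X}$ and $T:\F{X}\to Y$ with $TS=Id_Y$. The set $W=S(B_Y)$ is weakly precompact. Lemma \ref{gradient} with $\eps=1/2$ gives
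$$\norm{y^*}\leq2\liminf_n\norm{U_ny^*}_1\qquad(y^*\in Y^*).$$
Since $\mu$ is finite and $(U_n)$ is bounded with values in $L_\infty(\mu;X^*)$, the map $y^*\mapsto(U_ny^*)_n$ is an isomorphic embedding into an ultrapower of $L_r(\mu;X^*)$. This proves (1).

If $X$ is reflexive, we obtain a single bounded operator
\begin{equation}\label{U}
U:Y^*\to L_\infty(\mu;X^*)\quad\text{such that}\quad\norm{y^*}\leq2\norm{Uy^*}_1.
\end{equation}
Let $1<r<\infty$ and let $r'$ be the conjugate exponent. Then $U$ embeds $Y^*$ into the reflexive space $L_{r'}(\mu;X^*)$. So $Y$ is reflexive, and the adjoint of this embedding maps $L_r(\mu;X)$ onto $Y$.
\end{proof}

\begin{cor}\label{invariants}
Let $X$ and $Y$ be separable Banach spaces with the BAP which do not contain $\ell_1$. If $\F{X}$ and $\F{Y}$ are isomorphic, then $X^*$ and $Y^*$ have the same types and the same cotypes. Moreover, if one of $X$ and $Y$ is reflexive, or superreflexive, so is the other.
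\end{cor}

\begin{proof}
By \cite{GK}, each of the two spaces is isomorphic to a complemented subspace of the free space over the other. Apply Theorem \ref{necessary} with $r=2$. Type, cotype, reflexivity and superreflexivity all pass from a space $E$ to $L_2(\mu;E)$. The first two pass to ultrapowers and subspaces, and the last two pass to quotients.
\end{proof}

\section{Reflexive spaces with an unconditional basis}

We now show that the quotients which appear in Theorem \ref{necessary} cannot be avoided.

\begin{thm}\label{sufficient}
Let $X$ be a reflexive Banach space with an unconditional basis. Every quotient of $X$ with the AP is isomorphic to a complemented subspace of $\F{X}$.
\end{thm}

Godefroy and Kalton \cite{GK} embed $X$ in $\F{X}$ by sending $v$ to the functional $f\mapsto\E[Df(\xi)v]$, for a suitable random vector $\xi$. To pass to a quotient, we need directions in the kernel of the quotient map to be almost invisible to such functionals. We achieve this by cutting $v$ into blocks, giving each block a random sign, and spreading $\xi$ widely along the kernel at the scale of that block.

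After renorming, we assume that the basis of $X$ is $1$-unconditional, and we denote its projections by $P_j$. Let $Q:X\to Y$ be a quotient map, where $Y$ has the quotient norm and the AP. We first construct the blocks, by a convexity argument going back to Feder \cite{Fe}.

\begin{lem}\label{blocks}
There are finite rank operators $R_n,R_n'$ on $Y$ and finite-dimensional subspaces $X_n\subset X$, with $QX_n=R_nY$, which have the following properties. Here $(\alpha_n)$ denotes an arbitrary finitely supported sequence in $[-1,1]$.
\begin{enumerate}
\item $\norm{\sum\alpha_nR_n}\leq2$ and $\norm{\sum\alpha_nR_n'}\leq6$.
\item $R_m'R_n=0$ whenever $m\geq n+3$.
\item The subspace $Y_0=\{y:R_ny=0\text{ for all large }n\}$ is dense in $Y$, and there is an invertible operator $B$ on $Y$ with $By=\sum_nR_n'R_ny$ for $y\in Y_0$.
\item For every $y\in Y$ there are $x_n\in X_n$ such that $Qx_n=R_ny$ for all $n$, and $\norm{\sum\alpha_nx_n}\leq4\norm{y}$ for all $(\alpha_n)$.
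\end{enumerate}
\end{lem}

\begin{proof}
Since $Y$ is separable and reflexive, there is a bounded sequence $(T_j)$ of finite rank operators on $Y$ tending strongly to the identity. Let $F\subset Y$ be finite-dimensional and let $\pi$ be a projection onto $F$. Replacing $T_j$ by $T_j+(Id-T_j)\pi$, we may assume that every $T_j$ is the identity on $F$.

The operators $T_jQ-QP_j$ have finite rank, are uniformly bounded and tend strongly to $0$. View them as continuous functions on the product $B_X\times B_{Y^*}$, which is compact for the weak topologies. By dominated convergence they form a weakly null sequence. So they have convex combinations of arbitrarily small norm, involving only arbitrarily large indices.

Put $\eta_n=2^{-n}/10$. By induction we obtain integers $0=m_0<m_1<\cdots$, operators $M_n\in\conv\{P_j:m_{n-1}<j\leq m_n\}$ and finite rank operators $V_n$ on $Y$ such that
$$\norm{V_nQ-QM_n}\leq\eta_n\qquad\text{and}\qquad V_nV_j=V_j\quad(j<n).$$
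In particular $\norm{V_n}\leq2$ and $V_n\to Id$ strongly. Let $M_n=0$ and $V_n=0$ for $n\leq0$, and set
$$D_n=M_n-M_{n-1},\qquad R_n=V_n-V_{n-1},\qquad R_n'=V_{n+1}-V_{n-2}.$$

The $D_n$ are diagonal operators with nonnegative entries, and their sum is the identity. Hence $\norm{\sum\alpha_nD_n}\leq1$. Since $\norm{R_nQ-QD_n}\leq3\eta_n$ and $R_n'=R_{n-1}+R_n+R_{n+1}$, we get (1). If $m\geq n+3$, both $V_{m+1}$ and $V_{m-2}$ are the identity on $R_nY$, which gives (2).

The subspace $Y_0$ contains every $V_mY$, so it is dense. We have $R_n'R_n=R_n-V_{n-2}R_n$ and $M_{n-2}D_n=0$. For $n\geq3$ it follows that
$$\norm{V_{n-2}R_n}=\norm{V_{n-2}(R_nQ-QD_n)+(V_{n-2}Q-QM_{n-2})D_n}\leq6\eta_n+\eta_{n-2}=2^{-n}.$$
So $B=Id-\sum_{n\geq3}V_{n-2}R_n$ is invertible, and (3) holds.

Finally, let $F_n=QD_nX+R_nY$. Choose a finite subset of the unit sphere of $F_n$ whose convex hull contains $\frac34B_{F_n}$, and lift its points to vectors of norm at most $3/2$. These vectors and $D_nX$ span a finite-dimensional space $X_n'$, in which every $g\in F_n$ has a preimage of norm at most $2\norm{g}$. Put $X_n=X_n'\cap Q^{-1}(R_nY)$, so that $QX_n=R_nY$.

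Given $y\in Y$, pick $x$ with $Qx=y$ and $\norm{x}\leq2\norm{y}$. Then pick $v_n\in X_n'$ with $Qv_n=QD_nx-R_ny$ and $\norm{v_n}\leq12\eta_n\norm{y}$. The vectors $x_n=D_nx-v_n$ satisfy (4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{sufficient}]
Split the set $\{n:R_n'R_n\neq0\}$ into its three residue classes modulo $3$. For each class $J$, we will construct operators $S_J:Y\to\F{X}$ and $T_J:\F{X}\to Y$ such that
\begin{equation}\label{goal}
T_JS_Jy=\frac12\sum_{n\in J}R_n'R_ny\qquad(y\in Y_0).
\end{equation}
The sum of the three operators $T_JS_J$ is then $B/2$, so the identity of $Y$ factors through $\F{X}^3$. Kaufmann \cite{Ka} proved that $\F{X}$ is isomorphic to the $\ell_1$-sum of countably many copies of itself, so this gives the theorem. From now on $J$ is fixed and all indices belong to $J$. We write $A_n=R_n'Q$, so that $\norm{A_n}\leq6$.

\medskip

\noindent\emph{The random vector.} Write $X_n=H_n\oplus Z_n$ with $Z_n=X_n\cap\ker Q$, and let $\Lambda_n:R_nY\to H_n$ be the inverse of $Q_{|H_n}$. For each $n$ we make the following choices, in this order.
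\begin{itemize}
\item A smooth compactly supported function $\theta_n:R_n'Y\to[0,1]$, equal to $1$ on the unit ball, with $\norm{g}\,\norm{D\theta_n(g)}\leq2^{-n}$ for all $g$. One can take $\theta_n(g)=\theta(\gamma\log|g|)$, where $|\cdot|$ is a Euclidean norm, $\theta$ is smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and $\gamma>0$ is small.
\item A vector $b_n\in X_n$ such that $\theta_n$ vanishes on the ball of radius $1$ centered at $A_nb_n$. It exists because $A_nX_n=R_n'R_nY\neq\{0\}$.
\item A random vector $\zeta_n$ with a smooth compactly supported density on $H_n$, such that $\norm{A_n\zeta_n}\leq1/2$.
\item A random vector $\kappa_n$ with a smooth compactly supported density $\rho_n$ on $Z_n$, such that
\begin{equation}\label{spread}
\norm{b_n}\int_{Z_n}|\partial_z\rho_n|\leq\frac{2^{-n}\norm{z}}{1+\norm{\Lambda_n}}\qquad(z\in Z_n).
\end{equation}
A large dilate of any such density will do. If $Z_n=\{0\}$, we take $\kappa_n=0$.
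\end{itemize}
Let $c_n$ be uniformly distributed signs, and take all the variables $c_n,\zeta_n,\kappa_n$ independent. The random vector
$$\chi_n=\tfrac12(1-c_n)b_n+\zeta_n+\kappa_n\in X_n$$
is bounded in norm by some constant $\beta_n$. Choose numbers $t_n>0$ decreasing so fast that
$$6\sum_{n>m}t_n\beta_n<\frac{t_m}{2}\qquad\text{and}\qquad t_m\sup\{\norm{g}:\theta_m(g)\neq0\}\leq2^{-m}$$
for every $m$. We set $\xi=\sum_nt_n\chi_n$.

\medskip

\noindent\emph{The operator $S_J$.} Let $p_n$ be the density of $t_n(\zeta_n+\kappa_n)$ on $X_n$. It is smooth and compactly supported. With $\xi_n=\xi-t_n(\zeta_n+\kappa_n)$, define a linear map $s_n:X_n\to\F{X}$ by the Bochner integral
$$s_n(v)=-\E\Big[c_n\int_{X_n}\delta(\xi_n+w)\,\partial_vp_n(w)\,dw\Big].$$
If $f\in Lip_0(X)$ is of class $C^1$, an integration by parts gives
\begin{equation}\label{action}
\langle f,s_n(v)\rangle=\E\big[c_n\,Df(\xi)v\big].
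\end{equation}
By \eqref{smooth} with $\lambda=1$, these functions compute the norm of $\F{X}$.

Let $z\in Z_n$ and let $f$ be of class $C^1$ with $\norm{f}_L\leq1$. Condition on all the variables except $c_n$ and $\kappa_n$. For some fixed vector $x_0$, the conditional expectation of $c_nDf(\xi)z$ is
$$\frac12\int_{Z_n}DF(x_0+t_nw)z\;\rho_n(w)\,dw=-\frac1{2t_n}\int_{Z_n}F(x_0+t_nw)\,\partial_z\rho_n(w)\,dw,$$
where $F=f-f(\cdot+t_nb_n)$. Since $\norm{F}_\infty\leq t_n\norm{b_n}$, we deduce from \eqref{spread} that
\begin{equation}\label{kernel}
\norm{s_n(z)}\leq\frac{2^{-n}\norm{z}}{1+\norm{\Lambda_n}}\qquad(z\in Z_n).
\end{equation}

Now let $y\in Y$ and take $(x_n)$ as in Lemma \ref{blocks}(4). For every $N$, formula \eqref{action} gives
$$\Big\|\sum_{n\leq N}s_n(x_n)\Big\|\leq\E\Big\|\sum_{n\leq N}c_nx_n\Big\|\leq4\norm{y}.$$
The vector $z_n=\Lambda_nR_ny-x_n$ belongs to $Z_n$ and has norm at most $4(1+\norm{\Lambda_n})\norm{y}$. Together with \eqref{kernel}, this yields
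$$\Big\|\sum_{n\leq N}s_n(\Lambda_nR_ny)\Big\|\leq8\norm{y}.$$
The linear map $y\mapsto\sum_ns_n(\Lambda_nR_ny)$, defined on $Y_0$, therefore extends to an operator $S_J:Y\to\F{X}$.

\medskip

\noindent\emph{The operator $T_J$.} Define smooth maps $\varphi_m:X\to Y$ by
$$\varphi_m(x)=\theta_m(A_mx/t_m)\,A_mx.$$
We have $\varphi_m(0)=0$ and $\norm{\varphi_m}_\infty\leq2^{-m}$. By the choice of $\theta_m$,
$$\big\|D\varphi_m(x)-\theta_m(A_mx/t_m)A_m\big\|\leq6\cdot2^{-m}.$$
By Lemma \ref{blocks}(1), the partial sums of $\sum_m\varphi_m$ are $12$-Lipschitz. They converge uniformly to a Lipschitz map $\varphi$. Let $T_J:\F{X}\to Y$ be the operator such that $T_J\circ\delta=\varphi$.

We compute $D\varphi_m(\xi)$. If $n<m$ in $J$, then $n\leq m-3$, so $A_m\chi_n=0$ by Lemma \ref{blocks}(2). The terms of $\xi$ with $n>m$ contribute less than $1/2$ to $A_m\xi/t_m$, and $A_m\kappa_m=0$. Hence
$$\big\|A_m\xi/t_m-\tfrac12(1-c_m)A_mb_m\big\|<1.$$
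Near the point $A_m\xi/t_m$, the function $\theta_m$ is therefore equal to $1$ if $c_m=1$, and to $0$ if $c_m=-1$. That is,
$$D\varphi_m(\xi)=\tfrac12(1+c_m)A_m.$$
For $y^*\in Y^*$, the series $\sum_my^*\circ\varphi_m$ converges weak$^*$ to $y^*\circ\varphi$. So \eqref{action} gives, for $v\in X_n$,
$$\langle y^*,T_Js_n(v)\rangle=\sum_m\E\big[\tfrac12c_n(1+c_m)\big]\,y^*(A_mv)=\tfrac12\,y^*(A_nv).$$
Taking $v=\Lambda_nR_ny$ and summing over $n$, we obtain \eqref{goal}.
\end{proof}

\section{The spaces $\ell_p$ and $L_p$}

For the classical reflexive spaces, the conditions of the last two sections coincide. We will use the standard fact that, for a finite measure $\mu$ and $r<\infty$, the inclusion of $L_\infty(\mu)$ in $L_r(\mu)$ is completely continuous. It follows from dominated convergence once $L_\infty(\mu)$ is represented as a $C(K)$ space.

\begin{thm}\label{main}
Let $1<p<\infty$, let $X$ be $\ell_p$ or $L_p$, and let $Y$ be a Banach space which does not contain $\ell_1$. The following assertions are equivalent:
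\begin{enumerate}
\item $Y$ is isomorphic to a complemented subspace of $\F{X}$;
\item $Y$ has the AP and is isomorphic to a quotient of $X$.
\end{enumerate}
\end{thm}

\begin{proof}
Both $\ell_p$ and $L_p$ have an unconditional basis, so (2) implies (1) by Theorem \ref{sufficient}.

Assume (1). The space $\F{X}$ has the BAP by \cite{GK}, hence so does $Y$. By Theorem \ref{necessary}, $Y$ is isomorphic to a quotient of $L_p(\mu;X)$, and in particular it is reflexive. If $X=L_p$, then $L_p(\mu;X)$ is isometric to $L_p$ and we are done.

Let $X=\ell_p$ and let $p'$ be the conjugate exponent. The operator $U$ of \eqref{U} embeds $Y^*$ into $L_{p'}(\mu;\ell_{p'})$, which is the $\ell_{p'}$-sum of copies of $L_{p'}(\mu)$. Each coordinate $U^i:Y^*\to L_{p'}(\mu)$ of $U$ factors through the inclusion of $L_\infty(\mu)$. As $Y^*$ is reflexive, $U^i$ is compact.

Given $\eta>0$, we can thus find conditional expectations $\E_i$ with respect to finite partitions such that $\norm{U^i-\E_iU^i}\leq2^{-i}\eta$. For small $\eta$, the map $y^*\mapsto(\E_iU^iy^*)_i$ is still an isomorphic embedding. It takes its values in the $\ell_{p'}$-sum of the spaces $\E_iL_{p'}(\mu)$, which is isometric to $\ell_{p'}$. By duality, $Y$ is isomorphic to a quotient of $\ell_p$.
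\end{proof}

\noindent For $p=1$ the situation is different. The next result is the analogue for $\ell_1$ of Mason's theorem \cite{Ma} on $\F{\R^n}$.

\begin{thm}\label{DP}
The space $\F{\ell_1}$ has the Dunford--Pettis property. Each of its infinite-dimensional complemented subspaces contains $\ell_1$.
\end{thm}

\begin{proof}
Weakly compact operators factor through reflexive spaces \cite{DFJP}. So we must show that $\norm{Tu_k}\to0$ whenever $Y$ is reflexive, $T:\F{\ell_1}\to Y$ is an operator and $(u_k)$ is weakly null. It is enough to prove this along a subsequence.

Choose $y_k^*\in B_{Y^*}$ with $\langle y_k^*,Tu_k\rangle=\norm{Tu_k}$. We may assume that $(y_k^*)$ converges weakly to some $y^*$. Given $\eps>0$, apply Lemma \ref{gradient} to $W=\{u_k:k\in\N\}$. We get an operator $U:Y^*\to L_\infty(\mu;\ell_\infty^N)$ such that
$$\norm{Tu_k}\leq|\langle y^*,Tu_k\rangle|+\norm{U(y_k^*-y^*)}_1+2\eps.$$
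The first term tends to $0$ because $(u_k)$ is weakly null. The second tends to $0$ because the inclusion of $L_\infty(\mu)$ in $L_1(\mu)$ is completely continuous. Hence $\norm{Tu_k}\to0$.

Now let $Y$ be a complemented subspace of $\F{\ell_1}$ which does not contain $\ell_1$. Apply Lemma \ref{gradient} to a projection onto $Y$, with $W=B_Y$ and $\eps=1/2$. It embeds $Y^*$ into $L_2(\mu;\ell_\infty^N)$, so $Y$ is reflexive. The projection is then completely continuous by the first part, and $Y$ is finite-dimensional.
\end{proof}

\noindent We can now tell the classical spaces apart by their free spaces.

\begin{thm}\label{classif}
Let $\Sigma(X)$ be the set of all $q\in(1,\infty)$ such that $\ell_q$ is isomorphic to a complemented subspace of $\F{X}$. Then $\Sigma(\ell_1)=\emptyset$ and, for $1<p<\infty$,
$$\Sigma(\ell_p)=\{p\},\qquad\Sigma(L_p)=\begin{cases}\{p,2\}&\text{if }p\leq2,\\ [2,p]&\text{if }p\geq2.\end{cases}$$
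The spaces $\F{c_0}$, $\F{\ell_p}$ for $1\leq p<\infty$, and $\F{L_p}$ for $1<p<\infty$, $p\neq2$, are pairwise non-isomorphic.
\end{thm}

\begin{proof}
Theorem \ref{DP} gives $\Sigma(\ell_1)=\emptyset$. For $X=\ell_p$ or $L_p$ with $1<p<\infty$, Theorem \ref{main} shows that $q\in\Sigma(X)$ if and only if $\ell_{q'}$ embeds into $X^*$. It is classical that $\ell_{q'}$ embeds into $\ell_{p'}$ only when $q'=p'$, and that it embeds into $L_{p'}$ exactly when $p'\leq q'\leq2$ or $q'\in\{2,p'\}$ (see \cite{AK}). This gives the formulas, and the resulting sets are pairwise distinct for the spaces listed.

Finally, $c_0$ is isometric to a complemented subspace of $\F{c_0}$ by \cite{GK}. It is not isomorphic to a complemented subspace of any of the other spaces, by Theorems \ref{main} and \ref{DP}.
\end{proof}

\begin{rem}
For $2<q<p$, the space $\ell_q$ is complemented in $\F{L_p}$, although it does not embed linearly in $L_p$. In the other direction, Theorem \ref{necessary}(1) with $r=1$ shows that a complemented subspace of $\F{c_0}$ which does not contain $\ell_1$ has a dual of cotype $2$. So $\ell_q$ is not complemented in $\F{c_0}$ for $1<q<2$, and $\F{c_0}$ is not isomorphic to Pe{\l}czy\'nski's universal basis space. For other work on free spaces and this universal space, see \cite{Sm}.
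\end{rem}

\begin{rem}
Let $1<p<\infty$ and let $Y$ be a Banach space not containing $\ell_1$ such that $\F{Y}$ is isomorphic to $\F{\ell_p}$. By Theorem \ref{main}, $Y$ is isomorphic to a quotient of $\ell_p$. We do not know whether $Y$ must be isomorphic to $\ell_p$ when $p\neq2$.
\end{rem}

\end{document}
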